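\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\Spec{\operatorname{Spec}}
\def\ord{\operatorname{ord}}
\def\mult{\operatorname{mult}}
\def\rk{\operatorname{rk}}
\def\hgt{\operatorname{ht}}
\def\trdeg{\operatorname{trdeg}}
\def\div{\operatorname{div}}
\def\bbA{\mathbb A}\def\bbB{\mathbb B}\def\bbF{\mathbb F}\def\bbP{\mathbb P}\def\bbZ{\mathbb Z}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cO{\mathcal O}\def\cT{\mathcal T}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fg{\mathfrak g}\def\fj{\mathfrak j}\def\fm{\mathfrak m}\def\fq{\mathfrak q}\def\fX{\mathfrak X}
\def\oY{\overline Y}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
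\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Resolution and Tropical Compactifications]{Resolution of F-finite Schemes and Tropical Compactifications in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's resolution conjecture for F-finite schemes whose characteristic exceeds a bound depending only on the dimension. The resolution preserves the regular locus and commutes with all regular morphisms. By lifting it, we also resolve projective schemes over complete local rings of mixed characteristic with F-finite residue field, under a similar bound. As a consequence, a variety over a discretely valued field of large residue characteristic has an open subset with a tropical compactification transversal to all toric orbits, without extending the field.
\end{abstract}
\maketitle

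\section{Introduction and Statement of Results}

Tevelev \cite{Tev07} conjectured that every variety has a sch\"on very affine open subset. Luxton and Qu \cite{LQ} proved this in characteristic $0$, over a field and, after a finite extension, over a discrete valuation ring. Their toric embedding works in any characteristic once a normal crossing compactification is given.

\begin{Question}\label{ques}
Which of these compactifications exist in residue characteristic $p$?
\end{Question}

Over $k[[t]]$ or $\bbZ_p$ one has to resolve schemes which are not of finite type over a perfect field. So the question leads to the following problem.

\begin{Conjecture}[Grothendieck, {\cite[7.9.6]{EGA}}]\label{conj}
Every reduced quasi-excellent scheme has a resolution of singularities.
\end{Conjecture}

This is known in characteristic $0$ \cite{Hir64,Tem08}, and in dimension at most $3$ \cite{Lip78,CP19}. Perry and Schreieder \cite{PS} have recently sketched a proof that varieties over perfect fields have projective resolutions when $p$ is large relative to the dimension. Our results go beyond varieties, and the proofs do not use theirs.

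A scheme over $\bbF_p$ is \emph{F-finite} if its Frobenius is finite. This property passes to finite type extensions, localizations and completions. Define
\[
b_2=2,\qquad b_{c+1}=10\cdot2^c\,c!\,(c+2)^c(c+3)(c+5)\,b_c,\qquad p(n)=b_{n+1}.
\]

\begin{Theorem}\label{main1}
Let $X$ be a reduced Noetherian F-finite scheme of dimension at most $n$ and characteristic $p>p(n)$. Let $Z$ be a nowhere dense closed subset containing the singular locus. There is a projective morphism $X'\to X$, an isomorphism over $X\setminus Z$, such that $X'$ is regular and the preimage of $Z$ is an s.n.c.\ divisor. Its formation commutes with all regular morphisms.
\end{Theorem}

In particular varieties over $\bbF_p((t))$ and over function fields of any transcendence degree can be resolved, with the same bound on $p$. So can F-finite complete local domains and affinoid algebras. By functoriality every group of automorphisms lifts to the resolution, whether it is tame or not.

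Functoriality also forces a uniform bound on the ramification of $X'\to X$, and this bound lets us lift resolutions to mixed characteristic.

\begin{Theorem}\label{main2}
Let $R$ be a complete Noetherian local ring whose residue field is F-finite of characteristic $p>p(4n+3)$. Let $X$ be an integral projective $R$-scheme of dimension at most $n$ whose function field has characteristic $0$. Let $Z\neq X$ be a closed subset containing the singular locus and $V(p)$. There is a projective morphism $X'\to X$, an isomorphism over $X\setminus Z$, such that $X'$ is regular and the preimage of $Z$ is an s.n.c.\ divisor.
\end{Theorem}

We return to Question \ref{ques}. As in \cite[\S6]{LQ}, the closure $\oY$ of $Y\subset T_K$ in a toric scheme $\fX$ over a discrete valuation ring is a \emph{tropical compactification} if it is proper and $T\times\oY\to\fX$ is flat and surjective.

\begin{Theorem}\label{main3}
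Let $K$ be a complete discretely valued field with algebraically closed residue field of characteristic $p>p(4d+7)$. Every $d$-dimensional variety over $K$ contains a very affine open subset $Y$ with a tropical compactification $\oY\subset\fX$ over the valuation ring of $K$, such that $\oY$ is regular and the scheme $\oY\cap O$ is regular for every toric orbit $O$.
\end{Theorem}

These results do not settle Conjecture \ref{conj}. We say nothing about small primes or about residue fields of infinite $p$-degree. The resolution in Theorem \ref{main2} is not claimed to be functorial, and it may change regular points of characteristic $p$.

The proof of Theorem \ref{main1} alternates two canonical operations. The first bounds the multiplicity and the order of a discriminant by $p(n)$. It is a local version of Albanese's projection method \cite{Alb24,Abh66}, and it terminates by an asymptotic Lech inequality in the spirit of \cite{Mum77,HMQS}. The second is a weighted blow-up. It draws on Hironaka's maximal contact, on Villamayor's use of finite projections \cite{Vil14}, and on the logarithmic orbifold blow-ups of \cite{ATW}. This blow-up creates new singularities of the same dimension, but they have more torus symmetry than the old ones, and we resolve them by induction on the symmetry. As in Jung's method and in \cite{BP96}, the process ends with a tame cover branched along a normal crossing divisor.

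Section 2 contains preliminaries. The two operations are constructed in sections 3 and 4, and Theorem \ref{main1} is proved in section 5. Theorems \ref{main2} and \ref{main3} are proved in sections 6 and 7.

\section{Preliminaries}

\subsection{F-finite Schemes}
Until the end of section 5 all schemes are Noetherian and F-finite, $n$ is fixed, and $p>p(n)$. Such schemes are excellent \cite{Kun76}, and the affine ones embed in regular F-finite schemes \cite[13.6]{Gab04}. A regular F-finite ring is formally smooth over $\bbF_p$, and its module $\Omega$ of absolute differentials is finite projective.

For a local ring $R$ with residue field $\kappa$, let $R^\sharp$ be the completion of $R\otimes_{\bbF_p}\bar\kappa$ at the kernel of the map to $\bar\kappa$. If $\widehat R=\kappa[[y]]$ and $a$ is a $p$-basis of $\kappa$, then $R^\sharp=\bar\kappa[[y,a-\bar a]]$. In general $R\to R^\sharp$ is regular. If $R\to R'$ is regular and local, then $R'^\sharp$ is a power series ring over $R^\sharp\widehat\otimes\bar\kappa'$.

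\begin{Lemma}\label{coherence}
Suppose ideals $J_x\subset\widehat\cO_{X,x}$ are given for all $x\in X$, such that:
\begin{enumerate}
\item if $y\in\Spec\widehat\cO_{X,x}$ lies over $x'$, then $J_x$ and $J_{x'}$ agree in the completed local ring of $y$;
\item every integral closed subscheme has a dense affine open $Z$ such that the $J_x$, $x\in Z$, come from one ideal on the completion of $X$ along $Z$.
\end{enumerate}
Then the $J_x$ come from a coherent ideal on $X$.
\end{Lemma}

\begin{proof}
By induction on the dimension the lemma holds on the punctured spectrum of $\cO_{X,x}$. So there is $J\subset\cO_{X,x}$ with $\fm^a\widehat J\subset J_x\subset(\widehat J:\fm^a)$ for some $a$, and $J_x$ is extended from $\cO_{X,x}$. Spread it out near $x$. The set where it induces the given ideals is stable under generization by (1). By (2) it contains a dense open part of each irreducible closed set which it meets. Hence it is open.
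\end{proof}

\subsection{Canonical Modifications}

\begin{Definition}
A \emph{log pair} $(X,E,D)$ consists of a normal scheme $X$, effective Cartier divisors $E_1,\dots,E_n$, and a reduced divisor $D$ with no component in $E=\bigcup E_i$. We require that the equations of the $E_i$ through any point are part of a system of parameters, that the boundary $\partial X=D\cup E$ is the support of a Cartier divisor, and that $X\setminus\partial X$ is regular. A \emph{pair} is a log pair with $E=\emptyset$. A \emph{morphism} is a regular morphism under which the $E_i$ and $D$ pull back.
\end{Definition}

An ideal $\cJ$ on $X$ is \emph{invariant} if it is trivial off $\partial X$ and $a^*\cJ=b^*\cJ$ for any two morphisms $a,b:U\to X$. A \emph{canonical modification} on a class of log pairs assigns to each $X$ a map $X'\to X$ which is the normalized blow-up of some invariant ideal, compatibly with pullback by morphisms.

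By descent these constructions apply to Deligne--Mumford stacks. We will also take normalized root stacks of exceptional divisors. The coarse space of a composite of such steps is again the blow-up of an invariant ideal, because minus a combination of the exceptional divisors with rapidly decreasing coefficients is relatively ample. By descent from $X\otimes\bbF_p(\lambda)$, we may assume that our schemes contain an infinite field.

\begin{Lemma}\label{derivations}
Let $X=\Spec R$ be complete local, and let $X'\to X$ be a canonical modification with $X'$ regular and s.n.c.\ boundary. Let $\phi$ be an automorphism of $R[[\lambda]]$ which fixes $\lambda$, is the identity modulo $\lambda$, and preserves the log pair. Then $\partial\phi/\partial\lambda|_{\lambda=0}$ extends to a logarithmic derivation of $X'$.
\end{Lemma}

\begin{proof}
The automorphism lifts to $X'\times_R R[[\lambda]]$. The lift is the identity modulo $\lambda$, so it preserves each boundary component.
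\end{proof}

\subsection{Log Regular Schemes}
We use two results on quasi-excellent log regular schemes, valid also in mixed characteristic \cite[Exp.~VIII, 3.4.9, 1.1, 5.6.1; Exp.~VI, 3.2]{ILO}.

\begin{itemize}
\item[(A)] There is a sequence of normalized blow-ups over the boundary which makes the scheme regular with normal crossing boundary. It is functorial for strict regular morphisms.
\item[(B)] (Gabber) If a finite group acts tamely, and freely off the boundary, there is an equivariant sequence of normalized blow-ups over the boundary after which the quotient is log regular. It is functorial for strict regular equivariant morphisms preserving inertia groups.
\end{itemize}

We follow (A) by the barycentric subdivision. The boundary is then a union of regular divisors $E_i$ with normal crossings, where $E_i$ comes from the strata of codimension $i$. By functoriality, (B) applies to a tame log regular Deligne--Mumford stack which is a scheme off its boundary, and makes its coarse space log regular.

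\subsection{Torus Symmetry}
Call points of log pairs \emph{equivalent} if they are joined by a chain of relations $x\sim f(x)$ with $f$ a morphism.

A \emph{graded model} is a log pair on $\Spec B$, where $B$ is a domain graded by a lattice $M$ which its degrees generate. We require that $E_i$ and $D$ are homogeneous, and that $B$ has a unique maximal homogeneous ideal $\fq$, of height at most $n$. Let $M_0$ be the group of degrees of homogeneous units. Let $M_1\supset M_0$ be the group of degrees of homogeneous rational functions invertible off the boundary. Put
\[
c=\hgt\fq-\rk M/M_0,\qquad d=\rk M/M_1 .
\]
If $K_0$ is the field of rational functions of degree $0$, the dimension formula gives
\begin{equation}\label{complexity}
c=\dim B_0+\trdeg(K_0/B_0).
\end{equation}
Thus $c$ is the complexity of the torus action, and $0\le c,d\le n$. We order the pairs $(c,d)$ lexicographically.

\begin{Definition}
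A point has \emph{type} $\le\nu$ if it is equivalent to the point $\fq$ of a graded model with $(c,d)\le\nu$. A log pair has type $\le\nu$ if all its points do.
\end{Definition}

Taking $M=0$, every log pair of dimension at most $n$ has type $\le(n,0)$.

\begin{Lemma}\label{type}
A point has type $(0,0)$ only if $(X,\partial X)$ is log regular there, and the converse holds in dimension at most $n$. Type $\le\nu$ is preserved by generization, by canonical modifications, and by canonical sequences of blow-ups and roots of order prime to $p$.
\end{Lemma}

\begin{proof}
If $c=0$, then $B_0=K_0$ is a field and $B$ is a monoid algebra. If also $d=0$, the boundary is the whole toric boundary. The converse is the structure theorem for complete log regular rings.

Both the inclusion and the coaction $B\to B[M]$ are regular. Localizing $B[M]$ at an extended prime shows that every prime of $B$ is equivalent to the largest homogeneous prime inside it. It also shows that an invariant ideal of $B_\fq$ is extended from a homogeneous ideal, and the same holds for the later centres of a canonical sequence. So the result has \'etale charts $\Spec B'$, with $B'$ graded, of finite type and generically finite over $B$. At a homogeneous prime of $B'$ the number $d$ has not increased. Neither has $c$, by \eqref{complexity} and the dimension inequality. The case $B'=B$ covers generization.
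\end{proof}

\section{Projections and a Canonical Centre}

We attach two numbers $e,\delta$ to each point of a log pair, and an ideal to the locus where $e+\delta$ is largest.

First let $X$ be complete local with algebraically closed residue field $k$. Let $x_1,\dots,x_r$ be equations of the nonempty $E_i$. A \emph{projection} is a finite surjection $\pi=(x,y):X\to S=\Spec k[[x,y]]$. Its degree is the multiplicity of the ideal $(y)$ on the cycle $E_1\cdots E_r$. Let $e$ be the least degree. By Rees' theorem it is attained exactly when $y$ generates a reduction of the maximal ideal of $\cO_X/(x)$, and then we call $\pi$ \emph{minimal}.

For $f\in\cO_S$ let $\ord f$ be the order of $f(0,y)$. If $Z$ is an effective divisor on $X$, then $\ord\pi_*Z$ is the multiplicity of $(y)$ on $Z\cdot E_1\cdots E_r$. So all minimal projections give the same value, and it is the least one.

Suppose $\deg\pi<p$. Then $\pi$ is tame. Let $R_\pi$ be the part of its ramification divisor outside $E$. This is the divisor of the logarithmic form $\omega_\pi=d\log x\wedge dy$. Let $\Delta_\pi$ be an equation of $\pi_*(R_\pi+D)$. Put $\delta=\ord\Delta_\pi$ for a minimal $\pi$, and $\delta=\infty$ if $e\ge p$.

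Assume now that $\delta>0$ and $e+\delta\le p(n)$. Put $N=p(n)!$, which is prime to $p$. Embed $X$ in a regular complete local scheme $A$, with the $x_i$ lifted to part of a coordinate system. Given a minimal $\pi$, write $A=\Spec k[[x,y,z]]$, where each $z_l|_X$ has trace zero over $S$. Let $T^e+\sum a_{li}T^{e-i}$ be the characteristic polynomial of $z_l|_X$. Minimality means that $\ord a_{li}\ge i$.

Give $a_{li}$ weight $i$ and $\Delta_\pi$ weight $\delta$. Let $\cG_S$ be the integral closure of the ideal generated by all
\begin{equation}\label{generators}
(\partial_1\cdots\partial_jf)^{N/(w-j)},\qquad 0\le j<w,
\end{equation}
where $f$ is one of these functions, $w$ is its weight, and the $\partial_i$ are derivations of $S$ logarithmic along $x$. Let $\cG_A$ be the integral closure of $\cG_S\cO_A+(z_l^N)_l$.

\begin{Proposition}\label{independence}
\begin{enumerate}
\item If $\pi$ is minimal and $\deg\pi'<p$, then $\ord\Delta_\pi\le\ord\Delta_{\pi'}$. In particular $\delta$ is well defined.
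\item The ideal $\cG_A$ does not depend on $\pi$ or $z$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $C$ be the completed algebraic closure of $k((\tau))$. Take a $C$-point $P$ of $A$ with all $x_i(P)\ne0$, and $\rho<1$ in $|C^*|$. The \emph{ball} $\bbB$ of radius $\rho$ at $P$ is given by
\[
|x/x(P)-1|,\ |y-y(P)|,\ |z-z(P)|\le\rho .
\]
It does not depend on the coordinates. By Taylor's formula, $|\cG_A(P)|\le\rho^N$ if and only if $|z(P)|\le\rho$ and each $f$ of weight $w$ is bounded by $\rho^w$ on $\pi\bbB$. Since the $z_l$ have trace zero, this is equivalent to the two conditions
\[
\text{(i) } X\cap\pi^{-1}(\pi\bbB)\subset\bbB,\qquad
\text{(ii) } \sup\nolimits_{\pi\bbB}|\Delta_\pi|\le\rho^\delta .
\]

Suppose (i) holds, so that $X_\bbB=X\cap\bbB$ is finite of degree $e<p$ over the polydisc $\pi\bbB$. The Gauss valuation is then unramified in $X_\bbB$. Hence, for logarithmic derivations $\partial$ of $S$, the operators $\rho\partial$ preserve the valuation rings of the Shilov points of $X_\bbB$. A function on $A$ varies by at most $\rho$ on $\bbB$, so its derivatives have norm at most $1$ at those points. Therefore
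\begin{equation}\label{cauchy}
|\omega_{\pi'}/\omega_\pi|\le1\quad\text{at the Shilov points of }X_\bbB .
\end{equation}

Take $y(P)=z(P)=0$ and $x(P)$ very small. Then (i) holds, and the Gauss norm of $f$ is $\rho^{\ord f}$. Taking norms down to $S$ in \eqref{cauchy} gives
\[
\ord\pi_*(R_\pi+D)\le\ord\pi_*(R_{\pi'}+D)\le\ord\pi'_*(R_{\pi'}+D).
\]
This proves (1).

For (2), let $\pi'$ be minimal too, and let $\bbB$ satisfy (i) for $\pi$. Rescale $\bbB$ to the unit polydisc. Let $\overline X$ be the reduction of $X_\bbB$, a cycle in affine space. Both projections reduce to affine linear maps.

Let $f$ be a linear form in $y,z$, and let $\chi(T,x,y)$ be its characteristic polynomial. By (i), $\chi(f,x,y)$ is bounded by $\rho^e$ on $\bbB$. Its rescaled reduction has degree $e$, and the top form is the initial form of $\chi(f,0,y)$. These initial forms cut out $\bbA^r\times\Gamma$, where $\Gamma$ is the tangent cone of $V(x)\subset X$. So the points of $\overline X$ at infinity lie in $\bbA^r\times\Gamma$. The linear part of a minimal projection vanishes on this cone only at the origin. Hence $\pi$ and $\pi'$ are both finite of degree $\deg\overline X$ on $\overline X$. It follows that $X_\bbB$ is finite of degree $e$ over $\pi'\bbB$, which is (i) for $\pi'$.

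By symmetry \eqref{cauchy} is now an equality. So in (ii) we may replace $\Delta_\pi$ by an equation of $\pi_*Z$, where $Z=R_{\pi'}+D$. A function of order $\delta$ is bounded by $\rho^\delta$ on $\pi\bbB$ exactly when its normalized reduction has degree $\delta$. For $\pi_*Z$ this degree is the degree of the reduction of the cycle $Z\cap\bbB$, and the same is true for $\pi'_*Z$. Thus (ii) holds for $\pi$ if and only if it holds for $\pi'$. The valuative criterion for integral closure finishes the proof.
\end{proof}

For a point $x$ of any log pair, define $e(x)$ and $\delta(x)$ using $\cO_{X,x}^\sharp$. These numbers are preserved by morphisms. For $b\le p(n)$, call the log pair \emph{$b$-bounded} if $e+\delta\le p(n)$ everywhere and $e+\delta\le b$ wherever $\delta>0$. An \emph{ambient} of $X$ is a regular scheme $A$ containing $X$ as a closed subscheme, with the $E_i$ extended to regular divisors with normal crossings. Ambients exist locally.

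\begin{Proposition}\label{centre}
The set $\{e+\delta\le p(n)\}$ is open, and $e,\delta$ are upper semicontinuous on it. If $X$ is $b$-bounded and $A$ is an ambient, there is a coherent ideal $\cG_A$ with zero set $\Sigma=\{\delta>0,\ e+\delta=b\}$ which induces the ideal above in $\cO^\sharp_{A,x}$ for each $x\in\Sigma$.
\end{Proposition}

\begin{proof}
A coefficient field and a reduction $y$ give a finite map from $\Spec\widehat\cO_{X,x}$ to $S=\Spec\kappa[[x,y]]$, which induces a minimal projection of $\cO_{X,x}^\sharp$. Formula \eqref{generators}, with absolute derivations, defines an ideal $J_x\subset\widehat\cO_{A,x}$ for $x\in\Sigma$. By Proposition \ref{independence} it is independent of the choices. Put $J_x=(1)$ for $x\notin\Sigma$.

At any other point of $\Spec\widehat\cO_{X,x}$ the same map shows, by Proposition \ref{independence}(1), that $e$ and $\delta$ are no larger. Both are unchanged exactly when $z=0$, $\ord a_{li}\ge i$ and $\ord\Delta\ge\delta$ there. This is the zero set of $J_x$, and at such a point the projection is again minimal. This gives condition (1) of Lemma \ref{coherence}.

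Let $Z$ be a small regular affine open subset of an integral subscheme of $X$. By formal smoothness the completion of $A$ along $Z$ retracts onto $Z$. Choose a reduction $y$ at the generic point. After shrinking $Z$, the completion of $X$ is finite over $\cO(Z)[[x,y]]$, and $\ord\Delta$ is constant on $Z$. So $e$ and $\delta$ are constant on $Z$, which proves the first assertion. If $Z\subset\Sigma$, then \eqref{generators} on $\cO(Z)[[x,y]]$ gives condition (2) of Lemma \ref{coherence}.
\end{proof}

\section{Bounding the Singularities}

Here $E=\emptyset$, so that $e=\mult X$ and $\delta=\mult R_\pi+\mult D$. The aim of this section is the following statement.

\begin{Proposition}\label{albanese}
Pairs of type $\le(n,n)$ have a canonical modification on which $e+\delta\le p(n)$ everywhere. The new boundary is the reduced preimage of the old one.
\end{Proposition}

We work one codimension at a time. Let $(R,\fm,\kappa)$ be a normal local ring of dimension $c$, with $2\le c\le n$. Let $Y\to\Spec R$ be a normalized blow-up carrying a pair whose boundary contains the closed fibre. Assume that $e+\delta\le b_c$ off the closed fibre. A subvariety is \emph{vertical} if it lies in the closed fibre, and \emph{horizontal} otherwise.

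Let $L$ be a very ample invertible ideal on $Y$, and put $V_0=H^0(Y,L^m)$. For $V\subset V_0$ of finite colength, let $Y_V\to Y$ be the normalized blow-up of the base ideal of $V$, with exceptional divisor $G_V$. The divisor $L_V=2mL-G_V$ is ample and is generated by $V_0V$.

The \emph{bad locus} of $Y_V$ is $\{e+\delta>b_{c+1}\}$. It is closed and vertical. If it is nonempty, let $V'\subsetneq V$ consist of the sections of $mL-G_V$ in $V$ which vanish on it. This is Albanese's projection from the span of the bad locus.

\begin{Proposition}\label{terminates}
For $m\gg0$ the process $V\mapsto V'$, started at $V_0$, reaches a model with empty bad locus.
\end{Proposition}

We compare the fall of a degree with the colength. For an integral $Z\subset Y_V$ of dimension $r\ge1$ and $W\subset V$, define $g_Z(V,W)\ge0$ as follows. If $Z$ lies in the base locus of $W$, it is $L_V^r\cdot Z$. Otherwise it is $(L_V^r-L_W^r)\cdot Z$, computed on the strict transform in a common model. This makes sense for horizontal $Z$ because $L_V-L_W$ is vertical. Extend linearly to effective cycles.

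For a cycle $Z=\sum m_iZ_i$ put $\cA=\bigoplus\cO_{Z_i}^{m_i}$. Below $q$ is a power of $p$, $F^q$ is the $q$-th power Frobenius, and $P_q=[\kappa:\kappa^q]$. The functor $F^q_*$ multiplies lengths over $R$ by $P_q$.

\begin{Lemma}\label{lower}
Let $Z$ be an effective $r$-cycle on $Y_V$, of multiplicity at least $\mu$ at finitely many closed points $z$ of the bad locus. Let $l$ be the length of the image of $V$ in the sum of the fibres at these points. Then $g_Z(V,V')\ge l\mu/(r+2)^r$.
\end{Lemma}

\begin{proof}
For $q\gg0$ the sheaf $\cF=F^q_*\cA\otimes L_V^{r+1}$ is $0$-regular by Serre vanishing, so it is globally generated. Its fibre at each $z$ has dimension at least $s=(1-o(1))P_q\mu q^r/r!$, since $\fm_z^{[q]}\subset\fm_z^q$. Choose $s$ sections independent at each $z$. Multiply them by $v_0V$, where $v_0\in V_0$ vanishes at no $z$. This shows that the image of
\[
H^0(\cA\otimes L_V^{(r+2)q})\to\bigoplus\nolimits_z\cA/\fm_z^{[q]}\cA
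\]
has length at least $ls/P_q$.

A section which is also a section of $L_{V'}^{(r+2)q}$ lies in the integral closure of $\fm_z^{(r+2)q}$. Since $\fm_z$ has a reduction with $r$ generators on $Z$, such a section maps to zero for $q\gg0$. By asymptotic Riemann--Roch the image has length at most $g_Z(V,V')((r+2)q)^r/r!+o(q^r)$. Let $q\to\infty$.
\end{proof}

\begin{Lemma}\label{upper}
Let $Z$ be a horizontal effective $r$-cycle on $Y$, of multiplicity at most $\mu$ off the closed fibre. For $m\gg0$ there is a constant $K$ such that, for all $V$,
\[
g_Z(V_0,V)\le3\cdot2^r r!\,\mu\,\ell(V_0/V)+K .
\]
\end{Lemma}

\begin{proof}
Put $\ell=\ell(V_0/V)$ and $g=((mL)^r-(mL-G_V)^r)\cdot Z$. Expanding and using nefness gives $g_Z(V_0,V)\le2^rg$. For a coherent sheaf $\cF$ put
\[
\lambda_q(\cF,d)=\ell\big(H^0(\cF(qm+d))/V^{[q]}H^0(\cF(d))\big),
\]
where twists are by $L$. The denominator vanishes on $qG_V$. So for $d$ of the order of $q$, asymptotic Riemann--Roch gives
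\begin{equation}\label{rr}
\lambda_q(\cA,d)\ge gq^r/r!-o(q^r).
\end{equation}
We bound the left side by the method of Monsky \cite{Mon83}.

Choose an exact sequence $0\to\cA(-a)^{P_pp^r}\to F^p_*\cA\to\cT\to0$ with $\dim\cT<r$. For large $d$ it gives
\[
\lambda_{pq}(\cA,p(d+a))\le p^r\lambda_q(\cA,d)+\lambda_q(\cT,d+a).
\]
Let $q$ be large and $(c+2)q\le d\le(c+2+3a)q$. Then $F^q_*(\cT(d))$ is $0$-regular. So $F^q_*$ of the module defining $\lambda_q(\cT,d)$ is a quotient of $(V_0/V)\otimes F^q_*H^0(\cT(d))$. The second factor has $O(P_qq^{r-1})$ generators, because $H^0(\cT(d))\otimes R/\fm^j$ has length $O((d+j)^{r-1})$. Thus $\lambda_q(\cT,d)\le K_1q^{r-1}\ell$, with $K_1$ independent of $m$ and $V$.

Start at a large $q_0$ with $d_0=(c+2)q_0$, and iterate $(q,d)\mapsto(pq,p(d+a))$. With \eqref{rr} we get
\begin{equation}\label{monsky}
g/r!\le\lambda_{q_0}(\cA,d_0)/q_0^r+2K_1\ell/q_0 .
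\end{equation}

Hilbert--Kunz functions converge uniformly on an F-finite scheme \cite{Pol18}, and the Hilbert--Kunz multiplicity is at most the multiplicity. So for large $q_0$ the globally generated sheaf $\cF=F^{q_0}_*(\cA(d_0))$ has fibres of dimension at most $2\mu P_{q_0}q_0^r$ off the closed fibre. It is generated there by $s=2\mu P_{q_0}q_0^r+r$ general sections. For $m\gg0$ the resulting map $V_0^s\to H^0(\cF(m))$ has a cokernel of finite length $K_2$. Hence $P_{q_0}\lambda_{q_0}(\cA,d_0)\le s\ell+K_2$. Choosing first $q_0$ and then $m$ large, \eqref{monsky} gives $g/r!\le3\mu\ell+K_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{terminates}]
Let $D_V$ be the boundary of $Y_V$, and let $K_V$ be the divisor of a fixed rational absolute differential form of top degree. Put
\[
\alpha=L_V^c,\qquad\beta=D_V\cdot L_V^{c-1},\qquad\gamma=(K_V+(c+1)L_V)\cdot L_V^{c-1}.
\]
Here a horizontal cycle $Z$ contributes $-g_Z(V_0,V)$. Changing a divisor by that of a fixed rational function adds a constant independent of $V$. We study $\Phi=2\alpha+\beta+\gamma$.

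\emph{Each step lowers $\Phi$.} Let $G=L_V-L_{V'}$ on the normalized blow-up of the base ideal of $V'$ in $Y_V$. We have $\alpha-\alpha'=g_{Y_V}(V,V')\ge G\cdot L_{V'}^{c-1}$. The boundary of this blow-up is at most $G$ plus the strict transforms of the components of $D_V$ outside the base locus. Therefore
\[
(\alpha-\alpha')+(\beta-\beta')\ge g_{D_V}(V,V').
\]

Choose finitely many closed bad points $z$ which cut out $V'$ in $V$. Let $\widetilde Y$ be a normal model dominating $Y_V$, its blow-ups at these points, and $Y_{V'}$. Let $\omega$ be the direct image on $Y_{V'}$ of the sheaf of top forms regular in codimension one on $\widetilde Y$. For $q\gg0$ the sheaf $F^q_*\omega\otimes L_{V'}^{c+1}$ is $0$-regular. The Cartier operator $F^q_*\omega\to\omega$ is surjective in codimension one. So $\omega\otimes L_{V'}^{c+1}$ has a section $\eta$ whose divisor on $Y_{V'}$ is horizontal. As a form with values in $L_V^{c+1}$, it has an effective divisor $R_\eta$ on $Y_V$ with the same horizontal part. Therefore
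\[
\gamma-\gamma'\ge g_{R_\eta}(V,V').
\]

Suppose $e(z)<p$, and let $\pi$ be a minimal projection to $\kappa(z)[[y_1,\dots,y_c]]$. The Rees valuations $v$ of $\fm_z$ are the extensions of the order valuation of this ring, and they are tame. Along $v$, the pullback of a generating top form has order $c\,v(\fm_z)-1$, while $\eta$ has order at least $0$. Taking norms gives $\mult_zR_\eta\ge\mult_zR_\pi-c\,e(z)$. So at every $z$, including those with $e(z)\ge p$,
\[
(c+1)\mult_zY_V+\mult_zD_V+\mult_zR_\eta>b_{c+1}.
\]
One of the three multiplicities is at least $b_{c+1}/(c+3)$. Divide the points into three sets accordingly. One set imposes at least $\ell(V/V')/3$ conditions on $V$, so Lemma \ref{lower} gives
\begin{equation}\label{drop}
\Phi(V)-\Phi(V')\ge\frac{b_{c+1}}{3(c+3)(c+2)^c}\,\ell(V/V').
\end{equation}

\emph{The total fall is small.} Let $\eta_i$ be global generators of $\Omega_Y^{\mathrm{top}}\otimes L^{m_0}$. The process commutes with $R\to R(\lambda)$, so we may use $\eta_0=\sum\lambda_i\eta_i$ with indeterminate $\lambda_i$. Let $R_0$ be the horizontal part of its divisor.

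Take a minimal projection $\pi$ at a point of $Y$ off the closed fibre. Then $\pi_*R_0$ is defined by a polynomial of degree $e$ in $\lambda$. Since $\omega_\pi$ is a combination of the $\eta_i$, its value at general constants has order at most $\delta$, and so does one of its coefficients. Hence $R_0$ has multiplicity at most $e+\delta\le b_c$ everywhere off the closed fibre.

Write $g_Z$ for $g_Z(V_0,V)$, and $D_0$ for the horizontal boundary. The form $\eta_0$ is regular on each $Y_V$. Effective vertical cycles have nonnegative degree, and $L\cdot L_V^{c-1}$ is largest at $V=V_0$. So, up to constants,
\[
\alpha=-g_Y,\qquad\beta\ge-g_{D_0},\qquad\gamma\ge-g_{R_0}-(c+1)g_Y .
\]
The three cycles do not depend on $m$. For $m\gg0$, Lemma \ref{upper} gives
\[
\Phi(V_0)-\Phi(V)\le3\cdot2^cc!\,(c+5)\,b_c\,\ell(V_0/V)+K .
\]
By the definition of $b_{c+1}$, this slope is smaller than the one in \eqref{drop}. So $\ell(V_0/V)$ is bounded along the process.
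\end{proof}

\begin{proof}[Proof of Proposition \ref{albanese}]
We construct $X_c\to X$ by functorial blow-ups so that the image of $\{e+\delta>b_c\}$ has codimension at least $c$ in $X$. Start with $X_2=X$.

Let $\xi$ be a generic point of this image which has codimension $c$, and put $R=\cO_{X,\xi}$. Fix once and for all an enumeration of the integer combinations of the earlier exceptional divisors. Take the first one which gives a very ample ideal over $R$ for which the process terminates. It exists by Proposition \ref{terminates}. The final $V$ has a vertical base ideal on $X_c\times_X\Spec R$. Let $\cJ$ be the largest ideal on $X_c$ inducing these ideals for all such $\xi$, and let $X_{c+1}$ be its normalized blow-up.

Each of these operations commutes with regular morphisms. The codimension of the image of the bad locus is the same at equivalent points, and every point is equivalent to one of codimension at most $n$. So the bad locus of $X_{n+1}$ is empty.
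\end{proof}

\section{Induction on the Torus Symmetry}

We prove the following statement by induction on $\nu$.

\begin{Theorem}\label{canonical}
Pairs of type $\le\nu$ have a canonical modification $\mathsf F_\nu$ which is regular, and whose boundary is a union of canonically labelled regular divisors $E_1,\dots,E_n$ with normal crossings.
\end{Theorem}

Theorem \ref{main1} follows by applying $\mathsf F_{(n,0)}$ to the normalized blow-up of the reduced ideal of $Z$. For $\nu=(0,0)$ use Lemma \ref{type} and (A). From now on $\nu>(0,0)$, and $\nu^-$ is its predecessor.

Let $X$ be a $b$-bounded log pair of type $\le\nu$, with an ambient $A$. Let $A_1$ be obtained by the normalized blow-up of $\cG_A$, followed by the normalized $N$-th root stack of the exceptional divisor. Locally $\cG_A\cO_{A_1}=(t^N)$, and the boundary is $V(x_1\cdots x_rt)$. Define $X_1$ from $\cG_A\cO_X$ in the same way. For a minimal projection at a point of $\Sigma$, define $S_1$ from $\cG_S$.

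On $X$ the $z_l^N$ are integral over $\cG_S$. So $X_1$ is finite over $S_1$ and does not depend on $A$. Over the completed local ring, $X_1$ maps into the open part
\begin{equation}\label{product}
S_1\times\bbA^{\dim A-\dim S}\subset A_1,
\end{equation}
with coordinates $z_l/t$ on the second factor. At points outside $\Sigma$ we put $t=1$ and $S_1=S$.

\begin{Proposition}\label{gain}
Every point of $A_1$ in the image of $X_1$ has type $\le\nu^-$.
\end{Proposition}

\begin{proof}
Outside $\Sigma$ the type is $(0,0)$. Over $\Sigma$, by \eqref{product} and functoriality, we may take $X=\Spec B_\fq$ for a graded model with invariants $(c,d)\le\nu$. It suffices to show, for one minimal projection, that the points of $S_1$ have type $(0,0)$ or type $<(c,d)$.

We may assume $B_0$ is complete. Choose a graded subring $\mathbf k\cong B/\fq$ of $B$. Its fraction field $\kappa$ is a coefficient field of $B_\fq$. The ideal $\cG=\overline{\cG_A\cO_X}$ is homogeneous, and so is $\fg=\{f:f^N\in\cG\}$.

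\emph{Step 1: a projection adapted to the grading.} Take the $x_i$ homogeneous. Choose homogeneous $w_j$ giving a basis of $\fq/(\fq^2+\fg+(x))$. Start with any minimal projection over $\kappa$. The $z_l$ lie in $\fg$, so there are $u_1,\dots,u_\tau\in\fg\cap\cO_S$ whose linear parts modulo $x$ form a basis for those of $\fg\cap\cO_S$. Together $x,w,u$ have $h=\hgt\fq$ members.

The derivatives of order $i-1$ of $a_{li}$ lie in $\fg$, and $i<p$. So the degree $i$ part of $a_{li}|_{x=0}$ involves only $u$. On the tangent cone of $V(x)$, the equations $u=0$ therefore imply $z=0$, and $u=w=0$ defines the origin. Thus $(x,w,u)$ is a minimal projection, and we use it from now on. By the same argument,
\begin{equation}\label{initial}
\text{the initial form of }\Delta|_{x=0}\text{ involves only }u .
\end{equation}

Let $H$ be obtained from $\mathbf k[x,w]$ by completing its degree zero part. It is graded by the subgroup $M_H\subset M$ generated by $M_0$ and the degrees of $x,w$. It maps to $B$, and its completion is $\widehat H=\kappa[[x,w]]$.

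The condition $|\cG_S(P)|\le\rho^N$ depends only on the ball of radius $\rho$ at $P$, and $u_i^N\in\cG_S$. So $\cG_S$ is the integral closure of $(u_i^N)+\fa$ for an integrally closed ideal $\fa\subset\widehat H$. This ideal is the kernel of $\widehat H\to\widehat B/\cG$. The map $H\to B/\fg$ is onto, by the choice of $w$ and completeness. So $B/\cG$ is finite over $H$, and $\fa$ is extended from a homogeneous ideal of $H$.

\emph{Step 2: the type of $S_1$.} The charts of $S_1$ on which $\fa$ generates $\cG_S$ have regular maps to graded charts over $H$, with fibre coordinates $u_i/t$. The chart $t=u_1$ has a regular map to the normalization of $H[u_1,\fa/u_1^N]$. This ring is graded by $M_H\oplus\bbZ$, and $u_1$ is invertible off its boundary. The other $u_i$ are similar. As in Lemma \ref{type}, all points of $S_1$ have type $\le(c_H,d_H)$, where
\[
c_H=c-\tau+\rk M/M_H,\qquad d_H=\rk M_H/\langle M_0,\deg x\rangle .
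\]

Let $M'$ be $M/M_H$ modulo torsion, and let $Q\subset B$ be the part of $M'$-degree zero. The ideal $(x,w)B$ has height $h-\tau$, so $\fq\cap Q$ has height at least $h-\tau$. The dimension formula gives
\[
h=\hgt(\fq\cap Q)+\trdeg(B/Q)\ge h-\tau+\rk M'.
\]
So $c_H\le c$, and we are done unless $\rk M'=\tau$.

\emph{Step 3: the case $\rk M'=\tau$.} Now $\fq\cap Q$ has height $h-\tau$, and the $M'$-graded pieces of $B$ have rank at most one over $Q$. As $Q$ is a direct summand of $B$, above each prime of $Q$ lies a prime of $B$ of no greater height. Hence $(x,w)$ is a system of parameters of $Q$ at $\fq\cap Q$. So $\widehat Q$ is finite over $\widehat H$, of degree at most $e$.

No component of $R_\pi+D$ lies over a divisor of $\widehat H$. Indeed, its equation $f(x,w)$ would divide $\Delta$, contradicting \eqref{initial}. This has three consequences. The cover $\widehat Q/\widehat H$ is unramified in codimension one outside $E$. The divisors of $B$ over a divisor of $Q$ outside $E$ have multiplicity one. And none of them lies in $D$.

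By purity and Abhyankar's lemma, $\widehat Q$ is a Kummer cover of $\widehat H$. It is log regular, and each $V(x_i)$ is irreducible in it. Let $f$ be a homogeneous rational function of $M'$-degree zero which is invertible off $\partial X$. Its divisor on $Q$ lies in $E$, so a power of $f$ is a unit times a monomial in $x$. It follows that
\[
d\ge d_H+\rk\big(M'/\text{image of }M_1\big).
\]
So $(c_H,d_H)\le(c,d)$, and we are done unless the image of $M_1$ has finite index in $M'$.

\emph{Step 4: the remaining case.} We show that $(X,\partial X)$ is log regular. Replace $Q$ by its completed strict henselization. Choose rational functions $f_\chi$ of degree $\chi$, multiplicative in $\chi\in M'$. A power of $f_\chi$ is a unit off $\partial X$ times a rational function on $Q$. So $f_\chi$ has the same order along all divisors over a given divisor of $Q$ outside $E$. The class group of $\Spec Q\setminus E$ is trivial, so we can make all these orders zero.

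Then $B=\bigoplus f_\chi I_\chi$. The homogeneous divisors dominating $\Spec Q$ impose linear inequalities on $\chi$, and they lie in $D$ by the assumption on $M_1$. The remaining conditions bound the orders along $E$ by linear functions of $\chi$. So each $I_\chi$ is a monomial fractional ideal, $B$ is a regular base change of a monoid algebra, and $\partial X$ is its toric boundary.

By Lemma \ref{type} the point now has a graded model with $(c,d)=(0,0)$. Steps 1--3, applied to that model, give $(c_H,d_H)=(0,0)$.
\end{proof}

Let $U$ be the disjoint union of the completions along $X_1$ of finitely many affine \'etale charts of the $A_1$, for ambients covering $X$. Regard it as a pair. By Proposition \ref{gain} and Lemma \ref{type}, $\mathsf F_{\nu^-}(U)$ is defined. Pull back an invariant ideal defining it to $X_1$.

These pullbacks agree on overlaps and are invariant. Indeed, this can be checked over the rings $\cO_{X,x}^\sharp$. Two formal ambients are dominated by a third, smooth over both: take the locus in their product where the boundary equations agree up to the given units. By \eqref{product} the induced maps of the stacks $A_1$ are regular along $X_1$.

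Let $X'$ be the normalized blow-up of the resulting ideal. Let the $E_i'$ be the pullbacks of the boundary divisors of $\mathsf F_{\nu^-}(U)$, and let $D'$ be the rest of the preimage of $\partial X$. Over $\cO^\sharp_{X,x}$ the stack $X'$ is finite over the regular stack $S'=\mathsf F_{\nu^-}(S_1)$. So $(X',E',D')$ is a log pair, and it has type $\le\nu$ by Lemma \ref{type}.

\begin{Lemma}\label{progress}
The log pair $X'$ is $(b-1)$-bounded.
\end{Lemma}

\begin{proof}
Work over $\cO_{X,x}^\sharp$. Consider the substitutions $y_j\mapsto y_j+\lambda t$ and $x_i\mapsto x_i(1+\lambda t)$ over a completed local ring of $S_1$. By Taylor's formula they pull $\cG_S$ back to $(t^N)$. So they define automorphisms as in Lemma \ref{derivations}. Hence $t\partial$ is a logarithmic derivation of $S'$ for every logarithmic derivation $\partial$ of $S$.

Let $f$ have weight $w$. By induction on $j\le w$, the function $\partial_1\cdots\partial_jf/t^{w-j}$ is obtained from $f/t^w$ by a logarithmic differential operator of order at most $j$ on $S'$. Where this function is a unit, we get $\ord(f/t^w)\le j$.

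Let $x'$ lie over $x$. The map $X'\to S'$ is a projection at $x'$ of degree at most $e$, and its function $\Delta'$ divides $\Delta/t^\delta$. Some derivative of $\Delta$ of order $\delta$ is a unit. By Proposition \ref{independence}(1), $e(x')\le e$ and $\delta(x')\le\delta$.

If $x\in\Sigma$, one of the elements \eqref{generators} generates $(t^N)$ at $x'$. If it comes from $\Delta$, then $\delta(x')<\delta$. Otherwise $\ord(a_{li}/t^i)<i$ for some $l,i$. If we had $e(x')=e$, the projection would be minimal at $x'$, and the trace zero function $z_l/t$ would vanish there. Its characteristic coefficients $a_{li}/t^i$ would then have order at least $i$. So $e(x')<e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canonical}]
Apply Proposition \ref{albanese}. The result is $p(n)$-bounded and still has type $\le\nu$. Then apply the step $X\mapsto X'$ for $b=p(n),\dots,2$. At the end $\delta=0$ everywhere. So $D$ is empty, and each minimal projection has degree less than $p$ and is \'etale off $E$, by purity. By Abhyankar's lemma we have a log regular stack. It is a scheme off its boundary, and the orders of its stabilizers divide a power of $N$. Apply (B), pass to the coarse space, and apply (A). Every step is canonical.
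\end{proof}

\section{Extension to Mixed Characteristic}

Let $\Lambda$ be a complete discrete valuation ring of mixed characteristic with F-finite residue field. Let $s$ be a uniformizer, and assume $p\in(s^5)$. Put $P=\Lambda[[x_1,\dots,x_m]]$. Modulo $s^5$, a regular $P$-scheme cannot be told apart from one of characteristic $p$. We show that this precision is enough to principalize an ideal containing $s$, and then iterate. The lifting argument is Newton's method, as in \cite{Elk73}.

\begin{Proposition}\label{principal}
Let $W$ be regular, projective over $P$ and flat over $\Lambda$, with $p>p(\dim W+1)$. Let $I$ be an ideal containing $s^M$. There is a blow-up $W'\to W$, trivial off $V(s)$, such that $W'$ is regular, $V(s)\subset W'$ has s.n.c.\ support, and $I\cO_{W'}$ is invertible. For fixed $M$ it commutes with isomorphisms of $s$-adic completions of open subsets which preserve $I$ and $(s)$, and with adjoining one variable.
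\end{Proposition}

\begin{proof}
Once $I+(s)$ is invertible, $I$ is its product with an ideal containing $s^{M-1}$. So we may assume $s\in I$.

\emph{A model in characteristic $p$.} Near a closed point, write $\cO_W/s^5$ as a quotient of a regular F-finite ring $S$ of least dimension, and lift $s$ to $t$. The order of $t$ is at most that of $s$. Comparing Hilbert--Samuel functions gives $S/t^5\cong\cO_W/s^5$ near the point. Complete $S$ along $t$. By formal smoothness, any two such rings are isomorphic by a map inducing the identity modulo $t^5$.

Let $I_0\subset S$ correspond to $I$. Let $Y_0$ be the result of Theorem \ref{canonical} for the normalized blow-up of $I_0$, with boundary $V(t)$. In $\sharp$-completions of $S$, translating a coordinate by $\lambda t^2$ preserves $I_0$ and $(t)$. As in Lemma \ref{derivations}, $t^2\partial$ lifts to $Y_0$ for every derivation $\partial$ of $S$. Thus
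\begin{equation}\label{killed}
t^2\,\Omega_{Y_0/S}=0 .
\end{equation}

\emph{Lifting.} As $Y_0$ and $S$ are regular, $Y_0$ is locally given by $l$ equations $F(w)=0$ in $\bbA^l_S$. By \eqref{killed} there is a matrix $J$ with $J\cdot\partial F/\partial w=t^2$ on $Y_0$. Reduce $F$ modulo $t^5$ and lift it to $\widetilde F$ over $W$. This defines a formal $W$-scheme which agrees with the chart of $Y_0$ modulo $s^5$. At a closed point it has the embedding dimension of $Y_0$, and at least the dimension of $Y_0$. So it is regular. Moreover $s$ is a unit times a monomial and $I$ is invertible, because this is so modulo $s^5$.

Suppose $w$ solves $\widetilde F=0$ modulo $s^5$ in a complete $s$-torsion-free algebra. Multiplying by a lift of $J$, the equation $\widetilde F(w+s^3v)=0$ takes the form $v=v_0+s\,\psi(v)$. It has a unique solution. So two lifts of the same chart are related by a unique isomorphism over $W$ which is the identity modulo $s^3$. The lifts therefore glue to a formal scheme, proper over the completed affine open subset of $W$.

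The ample divisor of $Y_0$ is supported on $V(t)$, so it gives an ample divisor on the lift. By Grothendieck's existence theorem the lift is algebraic and projective. Off $V(s)$ it is \'etale by \eqref{killed}. It has degree one, as $Y_0\to\Spec S$ is an isomorphism at the generic points of $V(t)$. So it is the blow-up of an ideal containing a power of $s$.

By functoriality of $Y_0$, this blow-up does not depend on $S$. Isomorphisms between birational models are unique, and the ample divisors may be chosen invariant. So the local blow-ups glue, and the result has the stated functoriality.
\end{proof}

\begin{Remark}\label{exp}
Let $\eta$ be $p$ times a continuous $\Lambda$-derivation on an affine open subset of $W$. Then $\exp(\lambda\eta)$ is an automorphism of the $s$-adic completion of its product with $\bbA^1$. If this automorphism preserves $I$, it lifts. As in Lemma \ref{derivations}, $\eta$ then extends to a derivation of $W'$ which is logarithmic along $V(s)$.
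\end{Remark}

We use this with the following observation. Suppose that functions $w_i$ vanish at a point of $V(s)\subset W'$, and that $(\eta_jw_i)$ is invertible there for some logarithmic derivations $\eta_j$. Then the $w_i$ and the equations of the components of $V(s)$ are part of a regular system of parameters.

\begin{proof}[Proof of Theorem \ref{main2}]
By \cite{Tem08} we may assume that $X[1/p]$ is regular and $Z[1/p]$ is an s.n.c.\ divisor. Replace $R$ by its image in the function field. By Cohen's theorem it is finite over $P=\Lambda_0[[x_1,\dots,x_m]]$, where $\Lambda_0$ is a Cohen ring and $m<n$.

The scheme $X[1/p]$ embeds in $\bbP^{3n+2}$ over $P[1/p]$. Indeed, its fibre square and its projectivized relative tangent scheme have dimension at most $2n$. So $n+1$ general sections of a very ample bundle generate it, and $2n+1$ more separate points and tangent vectors.

Extend scalars to $\Lambda=\Lambda_0[\zeta_5,p^{1/5}]$, a tame Galois extension with group $G$. Let $W=\bbP^{3n+2}$ over the new ring $P$; it has dimension at most $4n+2$. All ideals below are $G$-invariant, so $G$ acts on each model.

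\emph{A regular model.} Let $I=(f_a)$ be the ideal of the closure of $X[1/p]$ in $W$, and let $c$ be its codimension. On a standard chart let $y$ denote all coordinates, including the $x_i$. Let $\fj$ be generated by $I$ and the $c\times c$ minors of $\partial f/\partial y$. Let $\fj'$ be generated by $I^2$ and the same minors with one column replaced by $f$. These ideals do not depend on the generators or on the chart. By the Jacobian criterion in characteristic $0$, some $p^M$ lies in $\fj$. Put $\fb=\fj'+p^M\fj$. Taylor's formula shows that the translations $y_j\mapsto y_j+p^M\lambda$ preserve $\fj$ and $\fb$.

Apply Proposition \ref{principal} to $\fj\fb$. By Remark \ref{exp} the $\eta_j=p^M\partial/\partial y_j$ are logarithmic on $W'$. At a closed point of the strict transform $X_1$ of $V(I)$, the ideal $\fj$ is generated by a minor $\det\Theta$, say $\Theta=(\partial f_i/\partial y_j)_{i,j\le c}$. Since $\fj'$ vanishes on $X_1$, the ideal $\fb$ is generated by $p^M\det\Theta$. By Cramer's rule $(f_1,\dots,f_c)=p^M\Theta w$ with $w$ regular. Differentiating gives $\eta_jw_i=\delta_{ij}$ on $X_1$. So $X_1=V(w)$ is regular.

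\emph{The boundary.} The rational map from $X_1$ to $X$ is defined off $V(s)$. Blowing up an ideal containing a power of $s$ makes it a morphism. Apply Proposition \ref{principal} to the product of the conjugates of this ideal, and call the result $X_2$.

On each member of a finite affine cover, let $g_j$ be equations of the horizontal components of $Z$ in $X_2$. They have normal crossings after inverting $p$. So for some $a$ there are derivations $\xi_j$ with $\xi_jg_j\equiv p^a\bmod g_j$ and $\xi_jg_i\in(g_i)$ for $i\ne j$. Take $M\ge2a+2$ and $\eta_j=p^{M-a}\xi_j$. Then $\exp(\lambda\eta_j)$ preserves each ideal $(g_i,p^M)$.

Principalize the product of these ideals. On the strict transform of $V(g_i)$ the function $w_i=g_i/p^M$ is regular and vanishes. At a point where several strict transforms meet, $\eta_jw_i=\delta_{ij}$. So the preimage of $Z$ is an s.n.c.\ divisor.

Finally $G$ acts tamely, and freely off $V(s)$. Apply (B), divide by $G$, and apply (A).
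\end{proof}

\section{Embeddings into Toric Schemes}

We deduce Theorem \ref{main3} by adding general hyperplane sections, following \cite[\S3]{LQ}. The only new point is that the special fibre need not be reduced.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $R$ be the valuation ring and $t$ a uniformizer. By Theorem \ref{main1} or \ref{main2}, an open subset of the variety is the complement of an s.n.c.\ divisor $D_1+\dots+D_r$ in a regular projective $R$-scheme $W$. Write $\div t=\sum a_iD_i$, and put $D_0=0$.

Choose $L$ so that all $L+D_i$ are very ample, and take a general basis of sections of each. By Bertini's theorem on the strata of the special fibre, the zero loci of these sections and the $D_i$ together form an s.n.c.\ divisor. Let $Y$ be its complement.

The sections embed $W$ in a product of projective spaces with hyperplane classes $h_i$, and $h_i-h_0$ restricts to $D_i$. Over this product take the total space of $\bigoplus_{i\ge1}\cO(h_i-h_0)$, with fibre coordinates $d_i$. Take its fibre product with the $\mathbb G_m$-bundle of $\cO(\sum a_i(h_i-h_0))$, with fibre coordinate $\epsilon$. The result is smooth and toric, and $\prod d_i^{a_i}/\epsilon$ is a primitive character. So
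\[
\fX=\Big\{\prod d_i^{a_i}=t\epsilon\Big\}
\]
is a regular toric scheme over $R$ with s.n.c.\ boundary.

The canonical sections of the $\cO(D_i)$ embed $W$ in $\fX$, and the toric divisors cut out the divisors chosen above. So $Y=W\cap T_K$ is very affine, and each nonempty $W\cap O$ is regular of the expected dimension. The orbits meeting $W$ form an open toric subscheme, and we replace $\fX$ by it. Then $T\times W\to\fX$ is a surjection of regular schemes whose fibres all have dimension $d$. Hence it is flat.
\end{proof}

\begin{Remark}
The fibre of $T\times\oY\to\fX$ over a point of $O$ is a torsor over $\oY\cap O$ under the stabilizer of that point. If the nonzero $a_i$ are prime to $p$, these stabilizers are smooth, and the compactification is sch\"on in the sense of \cite[\S6]{LQ}.
\end{Remark}

\end{document}
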